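\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{tikz}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\intr}{\operatorname{int}}

\title{Topologically mixing billiards in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are polygons whose billiard flow is \emph{topologically mixing}: any two open subsets of the three-dimensional phase space are joined by trajectories of every sufficiently large length. This holds for a residual set of right triangles and, for each $n\ge 16$, for a residual subset of a nonempty open set of $n$-gons.
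\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $P$ be a simple polygon in the plane. A \emph{trajectory} in $P$ is a unit speed path that is straight in the interior, reflects in the sides, and does not pass through a vertex. We record its position and its direction, so that it is a path in the \emph{phase space} $P\times S^1$. The resulting flow is the \emph{billiard flow}.

\begin{defn}
A polygon $P$ is \emph{topologically mixing} if for all nonempty open sets $U,V\subset \intr P\times S^1$ there is a $t_0$ such that, for every $t\ge t_0$, some trajectory of length $t$ starts in $U$ and ends in $V$.
\end{defn}

\begin{question}\label{q:mix}
Is any polygon topologically mixing?
\end{question}

If the angles of $P$ are rational multiples of $\pi$, then each trajectory takes finitely many directions and the flow is not even transitive. So an example must have an irrational angle.

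Call a polygon $Q$ \emph{rectilinear} if its sides are horizontal or vertical. For $\beta\in(0,\pi)$, let $Q_\beta$ be the image of $Q$ under the linear map $(x,y)\mapsto x+ye^{i\beta}$. A set is \emph{residual} if it contains a dense $G_\delta$. Each of the following theorems settles Question \ref{q:mix}.

\begin{thm}\label{thm:right}
For every rectilinear polygon $Q$, the polygon $Q_\beta$ is topologically mixing for a residual set of $\beta\in(0,\pi)$. The topologically mixing right triangles form a residual subset of all right triangles, and likewise for isosceles triangles.
\end{thm}

\begin{thm}\label{thm:open}
For every $n\ge16$ there is a nonempty open set of $n$-gons in which the topologically mixing ones are residual. If $n$ is allowed to vary, such open sets occur arbitrarily close, in the Hausdorff metric, to any given polygon.
\end{thm}

Two elastic point masses on a segment are equivalent to the billiard in a right triangle. So by Theorem \ref{thm:right}, that system is topologically mixing on each positive energy level for a residual set of mass ratios.

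The proofs are short, and that of Theorem \ref{thm:right} uses nothing deeper than the minimality of rational billiards in most directions. We do not obtain mixing in the measure-theoretic sense, a set of parameters of positive measure, or a residual subset of the whole space of $n$-gons.

\paragraph{Relation to prior work.}
Zemlyakov and Katok \cite{ZK} showed that a residual set of polygons is topologically transitive, and Kerckhoff, Masur and Smillie \cite{KMS} strengthened this to ergodicity. Bobok and Troubetzkoy \cite{BT} proved generic topological weak mixing for the billiard map, and Chaika and Forni \cite{CFo} proved generic weak mixing for the flow. A recent preprint \cite{OAI} proves weak mixing for every triangle with an irrational angle; we do not use it. None of these properties implies topological mixing, since they all allow an unbounded set of exceptional times. Whether a polygon can be mixing is a long-standing problem (see the survey \cite{Gut}), and Question \ref{q:mix} is its topological form.

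The closest results that we know concern a single direction. Chaika \cite{Cha} constructed a topologically mixing interval exchange. Chaika and Fickenscher \cite{CFi} showed that such exchanges are residual in non-degenerate Rauzy classes on at least four letters, and deduced that some billiard flows in a fixed direction in an L-shaped polygon are topologically mixing. They use long repetitions of two blocks of coprime lengths. Those flows live on a two-dimensional invariant surface, and to our knowledge no example was known on the full phase space.

Our starting point is Dozier's proof that saddle connections on the golden~L have unbounded bunching \cite{Doz}. There, high powers of parabolic elements produce long arithmetic progressions of periods, and Kronecker's theorem is used to bring several progressions into alignment. We have no Veech group at our disposal. In place of a parabolic element we use the twisting that occurs when a trajectory crosses periodic cylinders at a small angle. In Theorem \ref{thm:right}, Kronecker's theorem aligns the twists in a chain of cylinders, and then aligns two progressions of times with incommensurable steps.

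Several other ingredients are borrowed. That almost every perpendicular trajectory is periodic is due to Cipra, Hanson and Kolan for right triangles \cite{CHK}, and to Gutkin and Troubetzkoy for polygons with two side directions \cite{GT}; Troubetzkoy \cite{Tro} studied the beams that these trajectories form. Stable periodic trajectories go back to \cite{GSV}. Lemma \ref{lem:spread} refines the approximation argument of \cite{ZK}.

\paragraph{AI use and formalization.}
This note was produced by an AI model. The proofs have not been formalized.

\section{Proof of Theorem \ref{thm:right}}
\label{sec:right}

Given a polygon $P$, let $G\subset O(2)$ be generated by the linear parts $r_e$ of the reflections in the sides $e$. The \emph{unfolding} $S$ consists of the copies $gP$, $g\in G$, where the side $e$ of $gP$ is glued by a translation to the side $e$ of $gr_eP$. Vertices are removed. Trajectories in $P$ are the projections of straight segments in $S$, and the direction $\theta$ in $gP$ projects to $g^{-1}\theta$. A \emph{saddle connection} is a segment in $S$ with both ends at vertices.

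\begin{defn}
A polygon $P$ is \emph{spreading} if for every nonempty open $U\subset\intr P\times S^1$ there is a $D$ such that every trajectory that takes at least $D$ distinct directions meets $U$.
\end{defn}

We will see in Lemma \ref{lem:spread} that this property is residual. The main step is the following.

\begin{prop}\label{prop:main}
Let $Q$ be rectilinear, and let $F$ be the field generated by the coordinates of its vertices. If $\cos\beta$ is transcendental over $F$ and $P=Q_\beta$ is spreading, then $P$ is topologically mixing.
\end{prop}

We first fix some notation. Note that the hypothesis makes $\beta/\pi$ irrational.

\begin{itemize}
\item Put $u_k:=e^{ik\beta}$. The copies of $P$ in $S$ form a chain $(P_k)_{k\in\Z}$. Here $P_k$ is the image of $Q$ under $(x,y)\mapsto xu_k+yu_{k+1}$ for even $k$, and under $(x,y)\mapsto xu_{k+1}+yu_k$ for odd $k$. The copies $P_{k-1}$ and $P_k$ are glued along their sides parallel to $u_k$, and $E_k$ denotes the union of these sides. Put $\Sigma_K:=P_0\cup\dots\cup P_{K-1}$; its boundary is $E_0\cup E_K$.

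\item For even $k$, the direction $\theta$ in $P_k$ projects to $\theta-k\beta$. So a segment that crosses $\Sigma_K$ from $E_0$ to $E_K$ projects to a trajectory with at least $K/2$ directions.

\item The sides in $E_0$ are horizontal. The \emph{ray} from $x\in E_0$ is the vertical line that leaves $x$ into $P_0$, followed until it meets a vertex or $E_0$. If it meets $E_0$, we say that it \emph{returns}. Its \emph{height} is the largest $k$ such that it meets $E_k$. The trajectory of a returning ray hits a side perpendicularly and retraces itself. Thus a returning ray is half of a closed vertical line in $S$.

\item Let $\Sigma\subset S$ be a finite union of copies of $P$. A \emph{beam} in $\Sigma$ is a family of vertical segments that start on an open interval of a boundary side, cross $\Sigma$ without meeting a vertex, and all end on one boundary side. It develops onto a trapezoid in the plane.
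\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix $U$ and $V$. The plan is to follow a nearly vertical line that first winds around a cylinder through $U$ for most of the allotted time, then crosses finitely many other cylinders, and finally enters a long beam, where it visits $V$ many times. The cylinders and the beam are supplied by Lemma \ref{lem:perp} below. Let $e$ be the side given by that lemma. After rotating by $\pi$ if necessary, $P$ lies above $e$, and we identify $e$ with an interval in $\R$.

Since $P$ is spreading, Lemma \ref{lem:perp}(b) gives two returning rays from $e$, of different heights, whose trajectories meet $U$ and $V$ respectively. Let $w,w'$ be the lengths of the corresponding closed lines. By Lemma \ref{lem:perp}(c), $w'/w$ is irrational. Let $x_0\in e$ be the foot of the first ray. The rays near it return with the same length, so they form a cylinder. On this cylinder we use the coordinates $(x,y)$, where $x\in e$ and $y\in\R/w\Z$ is the vertical distance traveled from $e$. There are $y_0$ and $\epsilon>0$ such that
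\begin{equation}\label{eq:box}
|x-x_0|<\epsilon,\quad |y-y_0|<\epsilon,\quad |\theta-\pi/2|<\epsilon
\quad\Longrightarrow\quad (x,y,\theta)\text{ projects into }U.
\end{equation}
By Kronecker's theorem there is an $N$ such that $0,w',\dots,Nw'$ are $\epsilon/2$-dense modulo $w$. Let $V'$ be the set of points whose trajectory is defined for time $Nw'$ and lies in $V$ at each of the times $0,w',\dots,Nw'$. This set is open. It is nonempty because $V$ contains a point of period $w'$.

Choose $K$ larger than the height of the ray from $x_0$, and so large that every trajectory with at least $K/2$ directions meets $V'$. Cut $e$ into intervals as in Lemma \ref{lem:perp}(a). Among those whose beams end on $E_K$, take the one closest to $x_0$, and let $x_*$ be its endpoint nearest to $x_0$. We assume $x_*>x_0$; in the other case only the sign of the slope below changes. There are then cut points
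\[
p_0<x_0<p_1<\dots<p_m=x_*
\]
such that the rays from each $(p_{j-1},p_j)$ return. They form a cylinder $C_j$ of width $a_j=p_j-p_{j-1}$ and some circumference $w_j$, with $w_1=w$. The segment $[x_0,x_*]$ lies in the interior of $e$, so for some $\rho>0$ it has a neighborhood in $S$ containing the flat rectangle $[x_0,x_*]\times(-\rho,\rho)$.

For $s>0$, let $\gamma_s$ be the upward unit speed line of slope $s$ with $\gamma_s(0)=x_*$. Let $\mathcal S$ be the set of $s>0$ such that
\begin{equation}\label{eq:twist}
\operatorname{dist}(sa_j,\,w_j\Z)<\rho/m\qquad\text{for } j=2,\dots,m.
\end{equation}
These are the times at which a linear flow on a torus returns to a neighborhood of its starting point. By Kronecker's theorem, $\mathcal S$ is unbounded and has bounded gaps.

Let $s\in\mathcal S$, and follow $\gamma_s$ backward. While it crosses $C_j$, its vertical coordinate changes by $sa_j$. By \eqref{eq:twist} and induction, it reaches the boundaries above $p_{m-1},\dots,p_1$ inside the flat rectangle. So it passes through $C_m,\dots,C_2$ and enters $C_1$ without meeting a vertex. Its horizontal coordinate at time $-\tau$ is $x_*-\tau/\sqrt{1+s^2}$.

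Now follow $\gamma_s$ forward. If $s$ is large, it stays in the beam just to the right of $x_*$ until it reaches $E_K$, which takes a time at most $L$, with $L$ independent of $s$. By the choice of $K$, its projection lies in $V'$ at some time $c=c(s)\in[0,L]$. Hence it lies in $V$ at the times $c+jw'$, for $0\le j\le N$.

Finally, let $t$ be large. Choose $s\in\mathcal S$ with $s=t/(x_*-x_0)+O(1)$, and consider the points
\[
z_j:=\gamma_s(c+jw'-t),\qquad 0\le j\le N.
\]
Their horizontal coordinates are $x_0+O(1/t)$, so they lie in $C_1$. Their vertical coordinates are
\[
\text{const}+jw'\frac{s}{\sqrt{1+s^2}}\pmod w,
\]
and for large $t$ these are $\epsilon$-dense. The direction of $\gamma_s$ tends to the vertical. So by \eqref{eq:box}, some $z_j$ projects into $U$. The trajectory of length $t$ that starts there ends in $V$.
\end{proof}

\begin{lemma}\label{lem:perp}
Suppose that $\cos\beta$ is transcendental over $F$. Then there is a side $e\subset E_0$ with the following properties.
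\begin{enumerate}[(a)]
\item For every $K\ge1$, finitely many points cut $e$ into intervals, each of which is the base of a beam in $\Sigma_K$. At least one of these beams ends on $E_K$.
\item There are returning rays from $e$ of arbitrarily large height.
\item The lengths of two returning rays of different heights have irrational ratio.
\end{enumerate}
\end{lemma}

For the proof we need a standard fact about beams. It holds in the unfolding of any polygon.

\begin{lemma}\label{lem:beam}
Let $\Sigma\subset S$ be a finite union of copies of $P$, and let $E$ be a union of non-vertical boundary sides of $\Sigma$. Then finitely many points cut $E$ into bases of beams. If all these beams end on $E$, and $W\subset\Sigma$ is the union of their closures, then every point of the frontier of $W$ in $\Sigma$ lies on a vertical saddle connection in $\Sigma$.
\end{lemma}

\begin{proof}
Only finitely many vertical lines in $\Sigma$ issue from vertices. So only finitely many of the vertical lines that enter through $E$ meet a vertex before they leave $\Sigma$. On each complementary interval the lines stay side by side. They sweep out a strip, which does not overlap itself because each of its points can be traced back to a unique point of $E$. As $\Sigma$ has finite area, the strip leaves $\Sigma$, and so it is a beam.

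Suppose that all the beams end on $E$. A point $z\in W$ lies on a vertical segment, possibly passing through vertices, with both ends in the closure of $E$. If $z$ is not on a vertical saddle connection, then in one of the two directions it is joined to a non-vertex point of $E$ by a segment free of vertices. The same is then true of all points near $z$, so they also lie in $W$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:perp}]
The number $\cos k\beta$ is a polynomial of degree $k$ in $\cos\beta$ with integer coefficients. So the numbers $\cos k\beta$, $k\ge0$, are linearly independent over $F$. Each side of $P_k$ is a multiple of $u_k$ or $u_{k+1}$ by an element of $F$. Hence the vector of a saddle connection in $\Sigma_K$ has the form $\sum_{k=0}^Kc_ku_k$ with $c_k\in F$. If it were vertical, then $\sum c_k\cos k\beta=0$, and the vector would vanish. So $\Sigma_K$ contains no vertical saddle connection.

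Apply Lemma \ref{lem:beam} to $\Sigma_K$ and $E=E_0$. If no beam ended on $E_K$, then $W$ would be open and closed in the connected surface $\Sigma_K$ while missing $E_K$, which is impossible. Since $E_0$ has finitely many sides, one side $e$ carries a beam to $E_K$ for infinitely many $K$, and hence for all $K$. This proves (a).

The beams from $E_0$ to $E_K$ have total width at most the horizontal width of $E_K$, which is $O(|\cos K\beta|)$. This is arbitrarily small for suitable $K$. So almost every ray returns. In particular the base of each beam from $e$ to $E_K$ contains the foot of a returning ray, which proves (b).

For (c), we show that a returning ray of height $K$ has length
\begin{equation}\label{eq:length}
\sin\beta\,\sum_{k=0}^Kc_k\cos k\beta,\qquad c_k\in F,\quad c_K\ne0.
\end{equation}
Develop the ray in the plane, and mark the image of the origin of $Q$ in each copy through which it passes. The line of each side is at a distance in $F\sin\beta$ from the mark of its copy. When the ray crosses $E_k$, the mark is reflected in a line parallel to $u_k$, so its vertical coordinate changes by an element of $F\sin\beta\cos k\beta$. The vertical distances from the ends of the ray to the first and last marks lie in $F\sin\beta$. This gives the form \eqref{eq:length}, and $c_K\neq 0$ is clear if $K=0$.

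If $K\ge1$, the crossings of $E_K$ come in pairs, one pair for each passage through $P_K$. In such a passage the ray travels between two parallel lines a distance $d>0$ apart. The two reflections together move the mark by $2d$ perpendicular to these lines, toward the side to which the ray is heading. So each passage contributes $2d\,|\cos K\beta|>0$ to the term $k=K$, and $c_K\ne0$. Part (c) now follows from linear independence.
\end{proof}

It remains to produce spreading polygons. We state this in a form that also serves in Section \ref{sec:open}.

\begin{lemma}\label{lem:spread}
Let $\cX$ be a manifold that parametrizes a continuous family of $n$-gons. Let $a=(a_1,\dots,a_d)\colon\cX\to\R^d$ be a continuous open map such that the set of directions of the sides of $P\in\cX$ is $\{0,a_1(P),\dots,a_d(P)\}$ modulo $\pi$. Then the spreading polygons are residual in $\cX$.
\end{lemma}

\begin{proof}
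Let $U=B\times I$, where $B$ is a disc and $I$ is an arc, each from a countable basis. Let $\cX_U$ be the open set of polygons whose interior contains $\overline B$. It suffices to find an open dense subset of $\cX_U$ on which a bound $D$ for $U$ exists. We will use the standard fact that the number of reflections of a trajectory of length $L$ is bounded in terms of $L$, locally uniformly in the polygon.

Call $P^0\in\cX_U$ \emph{admissible} if $a(P^0)/\pi$ is a rational vector whose least common denominator $q$ satisfies $2\pi/q<|I|$. Admissible polygons are dense in $\cX_U$. For such a $P^0$, all but countably many $\theta_*$ have the following property (\cite{ZK}; see also \cite{MT}). No saddle connection projects to a direction in $\Theta:=\pm\theta_*+(2\pi/q)\Z$, and every half-infinite trajectory with directions in $\Theta$ is dense in $P^0\times\Theta$. Fix such a $\theta_*$. The set $P^0\times\Theta$ meets $U$.

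We claim that there are $L,\eta>0$ and an open neighborhood $\cN(P^0)\subset\cX_U$ of $P^0$ such that
\begin{equation}\label{eq:robust}
\begin{gathered}
\text{for $P\in\cN(P^0)$, every trajectory of length $L$ in $P$}\\
\text{whose initial direction is within $\eta$ of $\Theta$ meets $U$.}
\end{gathered}
\end{equation}
Otherwise there are trajectories that avoid $U$, in polygons tending to $P^0$, with lengths tending to infinity and initial directions tending to $\Theta$. By the bound on reflections, a subsequence converges locally uniformly to a path in $P^0$ with directions in $\Theta$, which is a trajectory except where it meets vertices. It meets a vertex at most once, by the choice of $\theta_*$. So its tail passes through $U$, and then so do the approximating trajectories. This proves the claim. Shrink $\cN(P^0)$ so that $|a_i(P)-a_i(P^0)|<\eta$ on it, for all $i$.

Let $P\in\cN(P^0)$, and consider a trajectory in $P$ that avoids $U$, with initial direction $\theta$. Its direction after $m$ reflections is
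\[
\pm\bigl(\theta-2\langle k_m,a(P)\rangle\bigr),
\]
where $k_m\in\Z^d$, $k_0=0$, and $k_m-k_{m-1}$ is zero or plus or minus a coordinate vector. Discard the final portion of length $L$, which accounts for a bounded number of directions. By \eqref{eq:robust}, no remaining direction is within $\eta$ of $\Theta$. Since $2\langle k_m,a(P^0)\rangle\in(2\pi/q)\Z$, the real numbers $\theta-2\langle k_m,a(P)-a(P^0)\rangle$ avoid the $\eta$-neighborhood of $\theta_*+(2\pi/q)\Z$. They move in steps of size less than $2\eta$, so they cannot jump over a component of that neighborhood. Therefore
\begin{equation}\label{eq:slab}
|\langle k_m,\,a(P)-a(P^0)\rangle|\le\pi .
\end{equation}

Now consider the set of $P$ that lie in $\cN(P^1)\cap\dots\cap\cN(P^d)$ for some admissible $P^1,\dots,P^d$ such that the vectors $a(P)-a(P^j)$ are linearly independent. For such a $P$, the $d$ inequalities \eqref{eq:slab} confine $k_m$ to a fixed finite set, so a bound $D$ exists. This set of polygons is open. To see that it is dense, start with any nonempty open set in $\cX_U$. Choose $P^1,\dots,P^d$ and then $P$ in it, each one lying in the neighborhoods $\cN$ of its predecessors, so that their images under $a$ are affinely independent. This is possible because $a$ is open.
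\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:right}]
Lemma \ref{lem:spread} applies to the family $Q_\beta$, with $d=1$ and $a=\beta$. The field $F$ is countable, so $\cos\beta$ is transcendental over $F$ for all but countably many $\beta$. The first assertion now follows from Proposition \ref{prop:main}.

If $Q$ is a square, then $Q_\beta$ is a rhombus. Folding it along one diagonal gives the isosceles triangle with base angle $\beta/2$, and folding along both gives the right triangle with an angle $\beta/2$. Folding sends trajectories to trajectories of the same length; those through the center of the rhombus can be avoided by a small perturbation. So both triangles are topologically mixing whenever the rhombus is.
\end{proof}

\section{Proof of Theorem \ref{thm:open}}
\label{sec:open}

Here we use a single cylinder that survives all small perturbations of the polygon. We begin by constructing it; see Figure \ref{fig:gadget}.

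\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=3.4]
\draw[thick] (1,0)--(0.227,0.728)--(0,0.18)--(-0.227,0.728)--(-0.542,0.432)--(-0.580,0.560)--(-0.740,0.410)--(-0.614,0.364)--(-1,0)--(-0.227,-0.728)--(0,-0.18)--(0.227,-0.728)--(0.542,-0.432)--(0.580,-0.560)--(0.740,-0.410)--(0.614,-0.364)--cycle;
\draw (0.873,0.12)--(-0.873,0.12)--(-0.887,-0.107)--(0.887,0.107)--(0.873,-0.12)--(-0.873,-0.12)--(-0.887,0.107)--(0.887,-0.107)--cycle;
\draw[dashed] (0,0.18)--(0.663,-0.483);
\draw[dashed] (0,-0.18)--(-0.663,0.483);
\node[left] at (-1,0) {$p$};
\node[right] at (1,0) {$q$};
\node at (0.01,0.43) {$v^+$};
\node at (0.01,-0.45) {$v^-$};
\node at (0.75,-0.55) {$e^+$};
\node at (-0.73,0.57) {$e^-$};
\node at (0.37,-0.31) {$r^+$};
\node at (-0.34,0.31) {$r^-$};
\end{tikzpicture}
\caption{A $16$-gon, the core of the cylinder $C$, and the first segments of $r^\pm$ (dashed).}
\label{fig:gadget}
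\end{figure}

Fix a small $\delta>0$ and put $r=\sin\delta$. Take the rhombus with opposite vertices $p=(-1,0)$ and $q=(1,0)$ and with angle $(\pi-\delta)/2$ at both. Two successive reflections in the sides at $p$ preserve the distance of a line from $p$, and likewise at $q$. For $|u|<r$, start a trajectory moving left at height $r+u$. It leaves the corners $p,q,p,q$ in the directions $\delta,\pi,-\delta,\pi$, on lines at distances $r+u,\ r-u,\ r-u,\ r+u$ from those corners. So it is periodic, with horizontal strands at heights $r+u$ and $-r+u$.

Remove from the rhombus the two cones with apexes $v^\pm=(0,\pm3r/2)$ and half-angle $\pi/8$ that open upward and downward respectively. The trajectories with $|u|<r/2$ are unaffected and form a cylinder $C$. In each period, one boundary of $C$ meets only the vertex $v^+$, once, and the other meets only $v^-$, once.

A trajectory just outside the first boundary is reflected by the cone near $v^+$. In the limit it continues along a trajectory $r^+$ that leaves $v^+$ in the direction $-\pi/4$ and reaches the boundary of the polygon near $(1/2,-1/2)$. Symmetrically, the past of a trajectory just outside the other boundary tends to a trajectory $r^-$ that arrives at $v^-$ from near $(-1/2,1/2)$. At each of these two points, attach a small trapezoid to the outside of the polygon along its shorter base, so that $r^\pm$ enters it and hits the longer base $e^\pm$. The interior angles at both ends of $e^\pm$ are acute.

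The result has $16$ sides. We may modify it anywhere away from $C$, the two trapezoids and the first segments of $r^\pm$. In particular, we may add any number of vertices, or join a tiny copy of it to any given polygon by a narrow channel. Fix an $n$-gon obtained in this way, rotated so that one side is horizontal. Let $\cO$ be a small neighborhood of it among the $n$-gons with that side horizontal. As coordinates on $\cO$ we use the directions of the other sides and the \emph{offsets} of all the sides, meaning the signed distances of their lines from the origin. We take $\cO$ to be a box in these coordinates.

The composition of the eight reflections along $C$ is the commutator of a rotation about $p$ and a rotation about $q$. So for every polygon in $\cO$ it is a translation, by a vector
\begin{equation}\label{eq:comm}
c=\lambda\,(q-p),
\end{equation}
where the complex number $\lambda\ne0$ depends only on the directions of the sides. Hence $C$, and the configuration just described, persist throughout $\cO$. We fix a lift of $C$ to $S$. Then $r^\pm$ lift to lines parallel to $C$.

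\begin{prop}\label{prop:open}
Suppose that $P\in\cO$ is spreading and has weakly mixing billiard flow, and that $r^+$ and $r^-$ each take infinitely many directions. Then $P$ is topologically mixing.
\end{prop}

\begin{proof}
Fix $U$ and $V$, and let $w$ be the circumference of $C$. Parametrize $r^-$ by negative times and $r^+$ by positive times, with the vertices $v^\pm$ at time $0$. Since $P$ is spreading, there are $\tau>\epsilon>0$ such that $r^-$ lies in $U$ during $[-\tau-\epsilon,-\tau+\epsilon]$.

By weak mixing, the product of the billiard flow with the rotation flow on $\R/w\Z$ is ergodic. So some trajectory visits $V$ at finitely many positive times that are $\epsilon/2$-dense modulo $w$. The starting points of the trajectories that visit $V$ at these same times form a nonempty open set, and $r^+$ meets that set. Hence $r^+$ lies in $V$ at times $b_1,\dots,b_m$ that are $\epsilon/2$-dense modulo $w$.

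Develop $C$ onto a strip $0<x<x_1$, with its trajectories running upward. The vertex $v^-$ appears at the points $(0,jw)$ and $v^+$ at the points $(x_1,y_1+jw)$, for $j\in\Z$. Let $\gamma_N$ be the line through $(0,w/2)$ and $(x_1,y_1+(N-\frac12)w)$. As $N\to\infty$, it passes $(0,0)$ and $(x_1,y_1+Nw)$ on the outside of $C$, at distance $O(1/N)$. The time between these two passages is $y_1+Nw+o(1)$. Before the first passage it converges to $r^-$, and after the second it converges to $r^+$.

So for all large $N$ and each $i$, the line $\gamma_N$ contains trajectories from $U$ to $V$ of every length within $3\epsilon/4$ of $\tau+y_1+Nw+b_i$. These intervals of lengths cover all large real numbers.
\end{proof}

\begin{lemma}\label{lem:escape}
For a residual set of $P\in\cO$, each of $r^\pm$ is infinite and takes infinitely many directions.
\end{lemma}

\begin{proof}
Let $e$ be $e^+$ or $e^-$. Say that a saddle connection \emph{touches} $e$ if it crosses a copy of $e$ or has an end at an endpoint of a copy of $e$. We first show that, for a residual set of $P$, no saddle connection parallel to $C$ touches $e$.

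There are countably many combinatorial types of saddle connection, a type being given by the initial copy, the sides crossed and the two end vertices. Fix a type that touches $e$ and is realized for some polygon in $\cO$. Its developed vector $h$ is given by a formula that is real analytic on $\cO$ and linear in the offsets. So the zero set of $h\wedge c$ is nowhere dense, unless $h\wedge c$ vanishes identically.

Suppose that it does. Let $h_e$ be the derivative of $h$ with respect to the outward offset of $e$. It depends only on the directions of the sides. The vector $c$ does not depend on the offset of $e$, so $h_e\wedge c\equiv0$. By \eqref{eq:comm}, we can turn $c$ by changing offsets alone. Hence $h_e\equiv0$.

On the other hand, compute $h_e$ at a polygon where the type is realized. Each crossing of $e$ contributes twice the unit normal to that copy of $e$, pointing forward. If the saddle connection has an end at an endpoint $v$ of $e$, then moving $e$ outward slides $v$ along the extension of the neighboring side. Because the angle at $v$ is acute, this lengthens the saddle connection to first order. So every contribution to $h_e$ has positive inner product with $h$, and there is at least one. Thus $h_e\ne0$, a contradiction. This proves the first claim.

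Take $P$ in this residual set, and assume also that the angles at the ends of $e^\pm$ are irrational multiples of $\pi$. Rotate $S$ so that $C$ is vertical. We treat $r^+$; the argument for $r^-$ is the same with time reversed. The line $r^+$ starts at a vertex and crosses a copy $\tilde e$ of $e^+$, at a point $z$. By the first claim it never ends at a vertex.

Suppose that it takes finitely many directions. At most two copies of $P$ give the same direction, so $r^+$ lies in the interior of a finite union $\Sigma$ of copies. Apply Lemma \ref{lem:beam}, with $E$ the union of all the non-vertical boundary sides of $\Sigma$. Then $z\notin W$, since the vertical line from $z$ continues forever without meeting a vertex or the boundary.

Walk from $z$ along $\tilde e$ until very close to an endpoint $v$, and then around $v$ on a small circle. Infinitely many copies of $P$ surround $v$, so this path reaches a boundary side of $\Sigma$ that ends at $v$. That side is not vertical, by the first claim, so the path has reached $W$. It therefore meets the frontier of $W$, and hence one of the finitely many vertical saddle connections in $\Sigma$. If the circle is small enough, this saddle connection crosses $\tilde e$ or ends at $v$. This contradicts the first claim.
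\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Chaika and Forni \cite{CFo} proved that the $n$-gons whose billiard flow is weakly mixing for Liouville measure form a residual set. Lemma \ref{lem:spread} applies to $\cO$, with $a$ the vector of directions of the $n-1$ unconstrained sides. Together with Lemma \ref{lem:escape}, this shows that the hypotheses of Proposition \ref{prop:open} hold on a residual subset of $\cO$. The rotations of the polygons in $\cO$ form an open set of $n$-gons, and all the properties involved are invariant under rotation. By construction, $\cO$ exists for every $n\ge16$, and it can be placed as close as we like to any given polygon.
\end{proof}

\end{document}
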